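# The bi-Lipschitz factorization problem: true in the plane, false in dimensions at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every orientation-preserving bi-Lipschitz homeomorphism of the plane is a composition of boundedly many maps of distortion close to 1. For $n\ge4$, we construct a compactly supported bi-Lipschitz homeomorphism of $\mathbb R^n$ that is not a finite composition of $\frac32$-bi-Lipschitz maps. This settles the bi-Lipschitz factorization problem in every dimension except three. We also characterize the planar homeomorphisms generated by Lipschitz vector fields.

## 1. Introduction

A *Lipschitz flow* is the time-one map of $\dot\phi_t=v_t(\phi_t)$, $\phi_0=\mathrm{id}$, where $v$ is measurable in $t$ and $\int_0^1(|v_t(0)|+\operatorname{Lip}v_t)\,dt<\infty$. Bigot and Gadat [BG] use such flows to fit invertible maps to data, and ask which maps can be represented in this way. They treat increasing functions of one variable using the path $(1-t)x+tf(x)$. In higher dimensions this path need not be injective.

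By Gronwall's inequality, a Lipschitz flow is a finite composition of maps of distortion close to 1. The representation question therefore leads to an old problem.

> **Factorization problem.** Is every orientation-preserving bi-Lipschitz homeomorphism of $\mathbb R^n$ or $S^n$ a finite composition of $(1+\varepsilon)$-bi-Lipschitz homeomorphisms, for every $\varepsilon>0$?

The affirmative answer is stated as a conjecture in [FM] and [FV]; see also [AIM, p. 184] and [DRS]. It is elementary for $n=1$ and, to my knowledge, was open for every $n\ge2$. The best previous results are these.

- Freedman and He [FH] factored logarithmic spirals. Sharp counts appear in [GM, AIPS].
- Fletcher and Markovic [FM] factored $C^1$ diffeomorphisms of $S^n$, with no bound in terms of the distortion.
- Fletcher and Vellis [FV] factored certain planar multitwists about Cantor sets of Assouad dimension less than 1.
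- David, Romney and Schul [DRS] factored bi-Lipschitz maps quantitatively outside a set of small measure.

For the analogous quasiconformal problem, McMillan [Mc] found global obstructions on certain closed manifolds of dimension at least 5, such as $S^3\times S^{n-3}$.

**Theorem A.** *For every $L\ge1$ and $\varepsilon>0$ there is $N$ such that every orientation-preserving $L$-bi-Lipschitz homeomorphism of $\mathbb R^2$ is a composition of $N$ homeomorphisms that are $(1+\varepsilon)$-bi-Lipschitz. The distortion of the partial compositions can be bounded in terms of $L$ alone.*

**Theorem B.** *For a homeomorphism $f$ of $\mathbb C$ the following are equivalent.*

1. *$f$ is a Lipschitz flow.*
2. *$f$ is a finite composition of maps $\mathrm{id}+w$ with $\operatorname{Lip}w<1$.*
3. *$\log\frac{f(x)-f(y)}{x-y}$ has a bounded continuous branch on $\{x\ne y\}$.*

**Theorem C.** *Let $n\ge4$. There is a bi-Lipschitz homeomorphism of $\mathbb R^n$, equal to the identity outside the unit ball and smooth except at one point, that is not a finite composition of $\frac32$-bi-Lipschitz homeomorphisms. Moreover, for some fixed $L$, compactly supported $L$-bi-Lipschitz diffeomorphisms isotopic to the identity can require arbitrarily many such factors.*

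The answers on spheres are the same. For the chordal metric $\chi$ one has $|x-y|=\chi(x,y)/(\chi(x,\infty)\chi(y,\infty))$. Thus a chordally $\lambda$-bi-Lipschitz map fixing $\infty$ is $\lambda^3$-bi-Lipschitz on $\mathbb R^n$. Conversely, a $\lambda$-bi-Lipschitz map of $\mathbb R^n$ fixing $0$ is chordally $\lambda^3$-bi-Lipschitz. It remains only to normalize partial compositions by rotations or translations, which themselves factor.

The case $n=3$ remains open. The proof of Theorem A uses compactness and gives no explicit $N$.

**Method.** In the plane we construct an infinitely long path $f_s\to f$ and closed sets $Z_k$ on which the path is stationary after time $k$ (§§3–4). Every reasonably short curve spends a definite length in these sets (§5). This allows us to prescribe derivatives, approximately, off $Z_k$. We can then run blocks of the path simultaneously without accumulating distortion (§6). The counterexample (§8) is independent of the planar proof.

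Several ideas are borrowed. The isotopy in Lemma 2 is that of Earle and McMullen [EM]. Treating separated levels simultaneously appears in [FV]. Lemma 8 follows constructions for purely unrectifiable sets [ACP, Ba]. Section 8 combines a maximal-stretch argument in the style of [BK, McM] with a version of the barbell diffeomorphisms of Budney and Gabai [BuG].

## 2. Tools

In §§2–7 homeomorphisms preserve orientation. The letters $C,c$ denote positive constants that may change from line to line.

**(T1)** A Lipschitz map of $\mathbb C$ has $\operatorname{Lip}u=\|Du\|_\infty$. Lipschitz maps that agree on a set have the same derivative almost everywhere on it. A continuous map that is $C$-Lipschitz on a closed set and locally $C$-Lipschitz off it is $C$-Lipschitz.

**(T2)** Let $u_t$ be a path of Lipschitz maps of $\mathbb C$, continuous for the seminorm $\operatorname{Lip}$, with $|(Du_t)^{-1}|\le C$ a.e. If $u_0$ is a bi-Lipschitz homeomorphism, so is every $u_t$. Indeed, if $u_s$ is one, then $\operatorname{Lip}u_s^{-1}\le C$, and adding a map of Lipschitz constant less than $1/C$ preserves the property.

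**(T3)** We use the measurable Riemann mapping theorem, compactness of normalized quasiconformal maps, and the Schauder estimate [AIM, Chapters 3, 5, 15]. The last says that if $h$ fixes $0,1$, has bounded dilatation, and has Beltrami coefficient bounded in $C^{1/3}(B(0,\frac12))$, then $Dh$ and $(Dh)^{-1}$ are bounded in $C^{1/3}(B(0,\frac14))$.

**(T4)** Douady and Earle [DE] extend each circle homeomorphism $\varphi$ to a homeomorphism $\operatorname{ex}\varphi$ of $\overline{\mathbb D}$ that is a diffeomorphism of $\mathbb D$. One has $\operatorname{ex}(\mathrm{id})=\mathrm{id}$ and $\operatorname{ex}(a\varphi b)=a(\operatorname{ex}\varphi)b$ for disc automorphisms $a,b$. Uniform convergence of circle homeomorphisms implies convergence of their extensions, uniformly and in $C^\infty_{\rm loc}(\mathbb D)$. We apply $\operatorname{ex}$ to quasiconformal self-maps of $\mathbb D$ through their boundary values.

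**(T5)** Let $X$ be a closed discrete subset of a plane domain $U$. There is a simply connected regular holomorphic branched covering of $U$ with local degree 3 over $X$ and 1 elsewhere. If $U=\mathbb C$ and $X$ has two points, the covering surface is $\mathbb D$ [Mi, Appendix E].

**(T6)** There is a 1-separated set $\mathcal D\subset\mathbb C$ such that, for each $\eta>0$, every sufficiently long segment passes within $\eta$ of $\mathcal D$ (Solomon and Weiss [SW]). We enlarge $\mathcal D$ to a maximal 1-separated set.

## 3. Straightening a map relative to a closed set

Let $Y\subset\mathbb C$ be closed, with at least two points. Write $Z$ for its set of accumulation points, $X=Y\setminus Z$, and $\Omega=\mathbb C\setminus Z$. Put
$$\delta(x)=\delta_Y(x)=\inf\{r: B(x,r)\text{ contains two points of }Y\}.$$
This function is 1-Lipschitz and vanishes exactly on $Z$. The *$\delta$-metric* is the length metric $|dz|/\delta$ on the components of $\Omega$. Along a path of bounded $\delta$-length from $x$, the function $\delta$ is comparable to $\delta(x)$, and the Euclidean length is $O(\delta(x))$.

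- $Y$ is *admissible*, with constant $A$, if for each $x\in\Omega$ the disc $B(x,A\delta(x))$ contains two points of $Y$ at distance at least $\delta(x)/A$.
- A homeomorphism $u$ is *$Y$-regular*, with constant $C$, if it is $C$-bi-Lipschitz, is $C^1$ on $\Omega$, and
$$|Du(x)-Du(y)|\le C\big(|x-y|/\delta(x)\big)^{1/3}\qquad(x,y\in\Omega).$$
 We call a bound of this form *Hölder at scale $\delta$*.
- A *$Y$-regular path* consists of $Y$-regular maps with a common constant, such that $\operatorname{Lip}(u_t-u_s)\le\omega(|t-s|)$ for a modulus of continuity $\omega$.
- A homotopy $\kappa_t$ with values in $\Omega$ is *controlled* if its tracks $t\mapsto\kappa_t(x)$ have a common modulus of continuity in the $\delta$-metric.

All statements below are quantitative: constants and moduli in a conclusion depend only on those in the hypotheses.

Let $Y$ be admissible and let $U$ be a component of $\Omega$. Let $\pi$ be the covering of $U$ in (T5), branched over $X\cap U$. Its domain is $\mathbb D$, and

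**(3.1)** $\pi$ is $C$-Lipschitz from the hyperbolic metric to the $\delta$-metric;

**(3.2)** for $s\le\frac18$, each component of $\pi^{-1}B(x,s\delta(x))$ has hyperbolic diameter at most $Cs^{1/3}$.

To prove (3.1), take the two points given by admissibility at $x$. The map $\pi$ either omits each of them or takes it always with multiplicity 3. It therefore lifts through the covering $\mathbb D\to\mathbb C$ branched over these two points. Liouville's theorem identifies its domain as $\mathbb D$, and Schwarz's lemma gives $|\pi'(0)|\le C\delta(x)$ when $\pi(0)=x$.

For (3.2), if $B(x,\delta(x)/4)$ misses $Y$, apply Schwarz's lemma to the inverse branches of $\pi$. Otherwise this disc contains a point $p\in X$, and $B(x,\delta(x)/8)\subset B(p,\delta(p)/2)$. Apply Schwarz's lemma to the lifts of $\zeta\mapsto p+\delta(p)\zeta^3$.

Each component of $\pi^{-1}B(p,\delta(p))$ contains just one critical point. By (3.1), the critical points are therefore uniformly separated.

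Now let $h:\mathbb C\to\mathbb C$ be quasiconformal. Choose a quasiconformal self-map $\tilde h$ of $\mathbb D$ with the Beltrami coefficient of $h\circ\pi$. Then $\pi_h=h\circ\pi\circ\tilde h^{-1}$ is holomorphic. By (T4), the map
$$\tilde\kappa_h=(\operatorname{ex}\tilde h)^{-1}\circ\tilde h$$
is independent of the choice and commutes with the deck group. In particular it fixes the critical points of $\pi$. By naturality and compactness, it moves points a bounded hyperbolic distance.

It thus descends, on every component of $\Omega$, to a homeomorphism $\kappa_h$ that fixes $X$ and moves $x$ by $O(\delta(x))$. Extend $\kappa_h$ by the identity on $Z$ and define
$$S_Yh=Sh=h\circ\kappa_h^{-1}.$$
This homeomorphism equals $h$ on $Y$, and $Sh\circ\pi=\pi_h\circ\operatorname{ex}\tilde h$.

**Lemma 1.** *The map $Sh$ is a $C^1$ diffeomorphism on $\Omega$. Suppose $Y_\nu$ are uniformly admissible, $\delta_\nu(0)=1$, $\pi_\nu(0)=0$, and uniformly quasiconformal maps $h_\nu$ converge locally uniformly to a homeomorphism $h$. Along a subsequence, $\pi_\nu$ converges, and the matrix functions $D(Sh_\nu)\circ\pi_\nu$ and their inverses converge with locally uniform Lipschitz bounds on $\mathbb D$. The limits depend only on $h$ and $\lim\pi_\nu$.*

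*Proof.* By (3.1) and (3.2) we may assume $\pi_\nu\to\pi$, with $\pi$ nonconstant. Normalize $\tilde h_\nu(0)=0$ and pass to a limit $\tilde h$. Then $\pi_{h_\nu}$ converges to the holomorphic map $h\circ\pi\circ\tilde h^{-1}$, and $E_\nu=\operatorname{ex}\tilde h_\nu$ converges smoothly to a diffeomorphism. The map $\tilde h$ is determined by $h\circ\pi$ up to a rotation, which does not affect the limit of $\pi_{h_\nu}\circ E_\nu$. The chain rule now gives the assertions away from the critical points of $\pi$.

Near such a point, $\pi_\nu$ has exactly one critical point $z_\nu$. Regarding complex numbers as real matrices,
$$D(Sh_\nu)(\pi_\nu z)=a_\nu(z)\,\big(E_\nu(z)-E_\nu(z_\nu)\big)^2\,DE_\nu(z)\,(z-z_\nu)^{-2}\,b_\nu(z),$$
where the complex functions $a_\nu,b_\nu$ converge smoothly to nonvanishing limits.

The map $E_\nu$ conjugates two elliptic transformations of order 3. So $DE_\nu(z_\nu)$ commutes with rotation by $2\pi/3$ and is complex linear. By Taylor's formula,
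$$\frac{E_\nu(z)-E_\nu(z_\nu)}{z-z_\nu}\qquad\text{and}\qquad (z-z_\nu)^2DE_\nu(z)(z-z_\nu)^{-2}$$
are uniformly Lipschitz and uniformly invertible near $z_\nu$. This proves the remaining bounds. It also shows that $D(Sh)$ extends continuously and invertibly across $X$. ∎

**Lemma 2.** *Let $Y$ be admissible and let $h$ be bi-Lipschitz.*

*(a) $Sh$ is $Y$-regular. If $h_t$ is uniformly bi-Lipschitz and uniformly continuous in $t$ for $\operatorname{Lip}$, then $Sh_t$ is a $Y$-regular path.*

*(b) There is a controlled isotopy $\kappa_t$ from the identity to $\kappa_h$ that fixes $Y$, with $\kappa_t^{\pm1}$ uniformly equicontinuous in the $\delta$-metric. If $h$ is $Y$-regular, then $Sh\circ\kappa_t$ is a $Y$-regular path from $Sh$ to $h$.*

*(c) Let $h'$ be bi-Lipschitz and equal to $h$ on $Y$. Put $V=\Omega\setminus\bigcup_{p\in X}B(p,\delta(p)/4)$. If a controlled homotopy $V\to\mathbb C\setminus Y$ joins the inclusion to $h^{-1}\circ h'$, then $Sh'=Sh$.*

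*Proof.* (a) Given $x\in\Omega$, translate and apply the same dilation in source and target so that $x=h(x)=0$ and $\delta(x)=1$. The resulting maps lie in a compact family. Lemma 1 and (3.2) give the bounds on $D(Sh)^{\pm1}$ and the Hölder estimate. Applying (T1) to $Sh$ and its inverse gives the bi-Lipschitz bound.

If $\operatorname{Lip}(h_\nu-h'_\nu)\to0$, the normalized maps have the same subsequential limits. By Lemma 1, $D(Sh_\nu)-D(Sh'_\nu)\to0$ uniformly on $\Omega_\nu$. Almost everywhere on $Z_\nu$ this difference equals $Dh_\nu-Dh'_\nu$. This proves the assertion about paths.

(b) Let $h^t$ have Beltrami coefficient $t\mu_h$, and put $\kappa_t=\kappa_{h^t}$. Move any given point of $\mathbb D$ to $0$, and normalize $\tilde h^t$ to fix $0$ and $1$. These maps lie in a compact family, and $\tilde h^t\circ(\tilde h^s)^{-1}$ has dilatation $1+O(|t-s|)$. By (T4), the maps $\tilde\kappa_t^{\pm1}(z)$ are uniformly equicontinuous in $(t,z)$ for the hyperbolic metric. Now (3.1) and (3.2) give the first assertion.

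Suppose $h$ is regular. Rescale so that $x=0$ and $\delta(x)=1$, and let $h^t$ fix $0,1$. By (T3), $(Dh^t)^{\pm1}$ is bounded in $C^{1/3}$ near $0$. It is uniformly continuous in $t$, by this bound and the locally uniform continuity of $h^t$ in $t$. Lemma 1 and the identity
$$D\kappa_t=\big(D(Sh^t)\circ\kappa_t\big)^{-1}Dh^t$$
give the same properties for $D\kappa_t$. Part (a) then gives them for $D(Sh\circ\kappa_t)$. The path is constant on $Z$, so (T1) finishes the proof.

(c) Lift the homotopy to $\pi^{-1}V$, starting at the inclusion. By (3.2), its tracks have bounded diameter. The set $\pi^{-1}V$ is the complement of a locally finite family of discs with disjoint closures and bounded hyperbolic diameters. It is therefore connected and accumulates at every point of the circle.

The lifted homotopy thus ends at the restriction of a lift $\tilde\kappa$ of $h^{-1}\circ h'$, and $\tilde\kappa$ has identity boundary values. Taking $\tilde h'=\tilde h\circ\tilde\kappa$ gives $\pi_{h'}=\pi_h$ and $\operatorname{ex}\tilde h'=\operatorname{ex}\tilde h$. ∎

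## 4. A path of approximations

Fix an $L$-bi-Lipschitz homeomorphism $f$ of $\mathbb C$. Unless stated otherwise, constants now depend only on $L$.

Let $|\theta|=1$, and let $\tau>0$ be a parameter. Call $(x,r)$ *$\theta$-taut* if there are a unit vector $e$, called a direction, and $\lambda>0$ such that
$$|f(x+\xi e)-f(x)-\lambda\theta\xi e|\le\tau r\qquad(\xi\in\mathbb R,\ |\xi|\le r/\tau).$$
Put
$$\Delta(z,y)=\min_{0\le t\le1}\big|(1-t)\theta(y-z)+t(f(y)-f(z))\big|.$$
The next lemma uses the fact that a line separates the plane.

**Lemma 3.** *One can choose $\tau,c_0>0$ so that the following holds. Suppose $0<r\le1$ and $(x,s)$ is $\theta$-taut for all $s\in[r,1]$, with direction $e$ at $s=r$. Then for $z\in\{x,x+re\}$,*
$$\Delta(z,y)\ge c_0|y-z|\qquad\text{whenever }10^{-4}r\le|y-z|\le1.$$

*Proof.* Let $u$ be $L$-bi-Lipschitz with $u(\xi)=\lambda\xi$ on $\mathbb R$, where $\lambda>0$. It preserves both open half-planes and both real rays. Hence $(1-t)y+tu(y)\ne0$ for $y\ne0$. Compactness and scaling give a lower bound $3c_0|y|$, and the same bound holds about every point of the line.

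Put $M=10^4+L/c_0$. By Arzelà–Ascoli, if $\tau$ is small enough, tautness of $(x,s)$ with direction $e_s$ implies $\Delta(z,y)\ge2c_0|y-z|$ for $z\in\{x,x+se_s\}$ and $s/M\le|y-z|\le Ms$. Only the case $z=x+re$, $|y-z|\ge Mr$ remains. There
$$\Delta(z,y)\ge\Delta(x,y)-Lr\ge 2c_0(|y-z|-r)-Lr\ge c_0|y-z|.\qquad∎$$

Fix this $\tau$. Fix also an integer $J\ge4\pi L/\tau^2$, and put $\theta_k=e^{2\pi ik/J}$.

**Lemma 4 (clusters).** *Let $0<\eta<10^{-3}$. For $x\in B(0,\eta)$, let $r(x)$ be the infimum of those $r\in(0,\eta]$ for which $(x,s)$ is $\theta$-taut for all $s\in[r,1]$, with $\inf\emptyset=\infty$. If $r\not\equiv\infty$, there is a compact set $T\subset\overline B(0,40\eta)$, with at least two points, such that:*

1. *$\Delta(z,y)\ge c_0|y-z|$ for $z\in T$ and $\delta_T(z)/4\le|y-z|\le1$;*
2. *$\delta_T(x)\le15r(x)$ on $B(0,\eta)$;*
3. *$T$ satisfies the admissibility condition, with an absolute constant, wherever $0<\delta_T\le\eta/100$.*

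*Proof.* Let $d(y)=\inf_x(r(x)+|x-y|)$, a 1-Lipschitz function. Call $z\in\overline B(0,40\eta)$ *good* if $\Delta(z,y)\ge c_0|y-z|$ for $d(z)/1000\le|y-z|\le1$. Zeros of $d$ are good, by Lemma 3 and continuity.

Suppose $d(y)\le s$, with $s>0$. We claim that a good point lies within $2s$ of $y$. Choose $x_1$ with $r(x_1)+|x_1-y|<2s$. If $r(x_i)\le4d(x_i)$, then $x_i$ is good by Lemma 3. Otherwise choose $x_{i+1}$ with $r(x_{i+1})+|x_{i+1}-x_i|<r(x_i)/4$. The process either stops or converges to a zero of $d$, and it stays within $2s$ of $y$. This proves the claim.

Suppose also that $s\le3\eta$. Put $x'=x_1+10se$, where $e$ is a direction for $(x_1,10s)$. If $d(x')\ge s$, then $x'$ is good by Lemma 3. Otherwise a good point lies within $2s$ of $x'$. In either case there is a good point at distance between $6s$ and $14s$ from $y$.

Let $T$ consist of the zeros of $d$ and a maximal set of other good points satisfying $|z-z'|\ge\max(d(z),d(z'))/100$. Then $T$ is compact. We have $\delta_T\ge d/100$ on $T$, which gives (1), and $\delta_T\ge d/201$ everywhere.

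Every good point $z$ is within $d(z)/99$ of $T$. Hence, whenever $d(y)\le s\le3\eta$ and $s>0$, the disc $B(y,15s)$ contains two points of $T$ at distance at least $s$. This gives (2) and (3). ∎

**Lemma 5 (nets).** *Let $Y$ be closed with $\delta$ bounded, and let $\eta>0$. There is $P\subset\mathbb C\setminus Y$ such that $Y^+=Y\cup P$ is closed and admissible with an absolute constant, and $c(\eta)\delta\le\delta^+\le\delta/4$. Every segment of length $\delta(x)/2$ starting at $x\in\Omega$ passes within $\eta\delta^+(p)/2$ of some $p\in P$.*

*Proof.* Cover $\Omega$ by discs $B_i=B(x_i,r_i)$, with $r_i=\delta(x_i)/100$ and the discs $\frac15B_i$ disjoint. For small $\sigma$, let $P$ be the union over $i$ of the points of
$$(\sigma r_i\mathcal D)\cap\Big(B_i\setminus\bigcup_{j<i}B_j\Big)$$
at distance at least $\sigma r_i$ from $Y$ and from all circles $\partial B_j$.

The disc $B(x,\frac34\delta(x))$ contains at most one point of $Y$. It meets boundedly many $B_i$, all of radius comparable to $\delta(x)$. Consequently distinct points of $Y^+\cap B(x,\delta(x)/2)$ are at least $c\sigma\delta(x)$ apart. By an area count, every subdisc of $B(x,\delta(x)/2)$ of radius $C\sigma\delta(x)$ contains a point of $P$. Here $c,C$ are absolute. So $\delta^+$ is comparable to $\sigma\delta$, and $Y^+$ is admissible, with absolute constants.

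The excluded neighbourhoods meet the given segment in boundedly many intervals of length $O(\sqrt\sigma\,\delta(x))$. A subsegment of length $c\delta(x)$ therefore stays well inside one cell. Apply (T6) to it, with $\sigma$ small in terms of $\eta$. ∎

**Proposition 6.** *Let $R_0>0$. There are closed sets $Y_0=R_0\mathbb Z^2\subset Y_1\subset\cdots$, with associated $Z_k,\Omega_k,\delta_k$, and a path $(f_s)_{s\ge0}$, with the following properties. All constants depend only on $L$.*

**(P1)** *$Y_k$ is admissible and $\delta_{k+1}\le\delta_k/2$.*

**(P2)** *$f_k=S_{Y_k}f$. The path $(f_s)_{k\le s\le k+1}$ is $Y_{k+1}$-regular and equals $f$ on $Y_k$.*

**(P3)** *There is a family of discs in $\Omega_k$, called $k$-traps, with two properties. Every segment of length $\delta_k(x)/2$ starting at $x\in\Omega_k$ contains a point $x'$ such that $B(x',c\delta_k(x))$ lies in a $k$-trap. If $x$ lies in a $k$-trap and $(x,s)$ is $\theta_k$-taut for all $s\in[r,\delta_k(x)]$, then $\delta_{k+1}(x)\le Cr$.*

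*Proof.* Suppose $Y=Y_k$ has been constructed, and put $\theta=\theta_k$. The constant $\eta=\eta(L)$ is chosen in Step 2.

*Step 1: the next set.* Take $Y^+=Y\cup P$ from Lemma 5. The traps are the discs $B(p,\eta\delta^+(p))$, $p\in P$. At each $p\in P$ use *local coordinates*: translate and dilate source and target so that $p=f(p)=0$ and $\delta^+(p)=1$. Call $p$ *active* if Lemma 4 applies there. Obtain $Y'=Y_{k+1}$ from $Y^+$ by replacing every active $p$ by its cluster $T_p$.

The set $Y'$ is closed and contains $Y$. For distinct $p,q\in Y^+$, the points replacing $p$ are within $|p-q|/20$ of it. Hence $\delta'\le2\delta^+\le\delta/2$, and $\delta'=\delta_{T_p}$ near $T_p$.

At each point with $\delta'>0$, either Lemma 4(3) applies or $\delta'\ge c(\eta)\delta^+$. In the second case, use the pair given by admissibility of $Y^+$, replacing active points by points of their clusters. Thus $Y'$ is admissible with a constant depending only on $\eta$, and not on the constant of $Y$. Property (P3) follows from Lemmas 5 and 4(2); its last assertion is automatic when $r>\eta\delta^+(p)$.

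*Step 2: a homotopy that separates the clusters.* Put $g=S_{Y^+}f$. Let $\psi_t$ be the isotopy from $g$ to $f$ given by Lemma 2(b). The constants of $g$ and $\psi_t$ do not depend on $\eta$.

Work in local coordinates at an active point, with cluster $T$. The discs $W=B(0,1/(4L))$ belonging to different active points are disjoint and contain no other point of $f(Y^+)$. For a small constant $R$, define a homotopy $\phi_t$ on $\overline B(0,2R)$ in three stages:

- interpolate linearly from $g$ to $Dg(0)$;
- move from $Dg(0)$ to multiplication by $\theta$ along a path of bounded length in $GL_2^+(\mathbb R)$, multiplied by a rotation making $w$ full turns, with $w\in\mathbb Z$ to be chosen;
- interpolate linearly from $y\mapsto\theta y$ to $f$.

Choose $R<\frac1{10}$ so small that the first stage is uniformly bi-Lipschitz and that $\phi_t,\psi_t$ map $\overline B(0,2R)$ into $W$. We have $\phi_t(0)=0$ and $\operatorname{Lip}\phi_t\le C$. For $40\eta<R$, Lemma 4(1) gives
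$$|\phi_t(y)-\phi_t(z)|\ge c|y-z|\qquad(z\in T,\ |y|\le2R,\ |y-z|\ge\delta_T(z)/4).\tag{4.1}$$
These constants do not depend on $\eta$ or $w$. Using also the equicontinuity of $\psi_t^{-1}$, we can fix $c_1>0$, and then $\eta$, so that
$$|\psi_t(y)|\ge c_1\ \ (|y|\ge R),\qquad |\phi_t(y)|\ge c_1\ \ (R\le|y|\le2R),\qquad \phi_t(T)\subset B(0,c_1/2).$$

On the annulus $R\le|y|\le2R$, let $\ell_t$ be the continuous logarithm of $\phi_t/\psi_t$ with $\ell_0=0$. Then $\ell_1$ is a constant in $2\pi i\mathbb Z$. For $w=0$ it is bounded, by equicontinuity in $t$. A bounded choice of $w$ therefore makes $\ell_1=0$.

Let $\chi$ decrease from 1 to 0 across the annulus. Define $\Phi_t=\phi_t$ inside the annulus and $\Phi_t=\psi_te^{\chi\ell_t}$ on it. Outside all these discs put $\Phi_t=\psi_t$. This is a homotopy from $g$ to $f$. It maps each annulus into $W\setminus B(0,c_1)$.

*Step 3: a flow that follows the clusters.* Set $v_t(\phi_t(z))=\partial_t\phi_t(z)$ for $z\in T$, and $v_t=0$ outside $B(0,c_1)$. By (4.1) this is $C$-Lipschitz. Extend its coordinates by McShane's formula, which preserves piecewise continuity in $t$, and sum over the active points.

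Let $H_t$ be the flow of this field and put $h_t=H_t\circ g$. These maps are uniformly bi-Lipschitz, with $\operatorname{Lip}(h_t-h_s)\le C|t-s|$. They equal $\phi_t$ on the clusters and $f$ on the rest of $Y'$. In particular $h_1=f$ on $Y'$.

We claim that $\kappa_t=h_t^{-1}\circ\Phi_t$ satisfies the hypothesis of Lemma 2(c) for $Y'$. Let $y$ belong to the corresponding set $V$.

If $|y|\le R$ in some active chart, (4.1) and the separation of the discs $W$ give $\operatorname{dist}(\kappa_t y,Y')\ge c\operatorname{dist}(y,T)$. The speed of the track is at most $C|\partial_t\phi_t(y)-v_t(\phi_t(y))|$. This expression is $C$-Lipschitz in $y$ and vanishes on $T$. So the track has bounded speed in the $\delta'$-metric.

For all other $y$ we have $\kappa_t y=g^{-1}\Phi_t(y)$. These tracks are controlled for $\delta^+$, avoid $Y^+$, and stay at distance at least $c\delta^+(p)$ from each cluster $T_p$. Along them $\delta'$ is comparable to $\delta^+$. This proves the claim, and hence $S_{Y'}h_1=S_{Y'}f$.

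*Step 4: the path.* Since $\delta^+$ is comparable to $\delta$, the map $g$ is $Y$-regular, and Lemma 2(c), applied to $g^{-1}\psi_t$, gives $S_Yg=S_Yf$. Concatenate the paths
$$S_Yf=S_Yg\ \longrightarrow\ g\ \longrightarrow\ S_{Y'}g\ \longrightarrow\ S_{Y'}h_1=S_{Y'}f.$$
The first two come from Lemma 2(b), for $Y$ and $Y'$ respectively. The third is $S_{Y'}h_t$. All three are $Y'$-regular and equal $f$ on $Y$. ∎

## 5. Short curves meet the sets $Z_k$

**Lemma 7.** *For each $\Lambda\ge1$ there are $K_1\in\mathbb N$ and $c>0$, depending only on $L,\Lambda$, with the following property. A curve of length at most $\Lambda|a-b|$ joining distinct points $a,b\in Y_k$ spends length at least $c|a-b|$ in $Z_{k+K_1}$.*

*Proof.* Rescale so that $|a-b|=1$, and parametrize the curve $\gamma$ on $[0,1]$ at constant speed. We will choose $\epsilon$ small, then $m\ge J$ with $2^{-m}\le\epsilon^2$, and finally $K_1$. Constants $C,c$ depend only on $L,\Lambda$.

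Put $\Gamma=(\gamma,f\circ\gamma)$ and $d_j=\delta_j\circ\gamma$ for $j\ge k$. The function $d_j$ is $\Lambda$-Lipschitz and at most $1+\Lambda$. Let $\mathcal I_j$ be the family of maximal dyadic intervals $I\subset[0,1]$ with $|I|\le\inf_Id_j$. They cover $\{d_j>0\}$, and $d_j$ is comparable to $|I|$ on $I$.

Obtain $\Gamma_j$ from $\Gamma$ by linear interpolation on each $I\in\mathcal I_j$. Then $|\Gamma_j-\Gamma|\le Cd_j$. The derivatives $\Gamma_j'$ are the orthogonal projections of $\Gamma'$ onto increasing subspaces of $L^2$. So for $K_1$ large there is $j\in[k,k+K_1-4m]$ with
$$\|\Gamma'_{j+4m}-\Gamma_j'\|_2\le\epsilon^2.$$

Let $E$ consist of the points where the Hardy–Littlewood maximal function of this difference exceeds $\epsilon$, together with the points of each $I\in\mathcal I_j$ within $\epsilon|I|$ of its endpoints. Then $|E|\le C\epsilon$. Write $v=(v_1,v_2)\in\mathbb C^2$ for the value of $\Gamma'_j$ on $I$. Comparing $\Gamma$ with $\Gamma_{j+4m}$, and using $d_{j+4m}\le2^{-m}d_{j+3m}$, gives
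$$|\Gamma(t+s)-\Gamma(t)-sv|\le C\epsilon\big(|s|+d_{j+3m}(t)\big)\qquad(t\in I\setminus E,\ |s|\le\epsilon|I|).\tag{5.1}$$

If $|\{d_j=0\}|\ge1/(4\Lambda)$, we are done. Otherwise, since $|\gamma(1)-\gamma(0)|=1$, the intervals with $|v_1|\ge\frac12$ have total length at least $1/(4\Lambda)$. Those that also satisfy $|E\cap I|\le\sqrt\epsilon|I|$ have total length at least $1/(8\Lambda)$. Fix one of them.

We have $1/L\le|v_2/v_1|\le L$. Choose $i\in[j+m,j+2m)$ with $|v_2/v_1-\lambda\theta_i|\le\tau^2/2$, where $\lambda=|v_2/v_1|$. On $I$ we have $d_i\le C\epsilon^2|I|$. So for $t\in I\setminus E$ and small $\epsilon$, (5.1) shows that $(\gamma(t),r)$ is $\theta_i$-taut, with direction $v_1/|v_1|$, whenever $d_{j+3m}(t)<r\le d_i(t)$. If in addition $\gamma(t)$ lies in an $i$-trap, then (P3) gives
$$d_{i+1}(t)\le Cd_{j+3m}(t)\le C2^{-m}d_{i+1}(t).$$
Hence $\gamma(t)\in Z_{i+1}$.

Let $G$ be the set of $t\in I$ for which $\gamma(t)$ lies in $Z_i$ or in an $i$-trap. For $t\in I\setminus E$ with $d_i(t)>0$, apply (P3) to the segment from $\gamma(t)$ in direction $v_1$. By (5.1), $G$ contains an interval of length $cd_i(t)$ within distance $2d_i(t)$ of $t$.

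The maximal function of $1_G$ is therefore at least $c$ almost everywhere on $I\setminus E$. The maximal inequality gives $|G|\ge c|I|$, with $c$ independent of $\epsilon$. For small $\epsilon$ we get $|G\setminus E|\ge c|I|/2$, and $\gamma(G\setminus E)\subset Z_{k+K_1}$. Sum over $I$. ∎

**Lemma 8.** *For each $\epsilon>0$ there are $K_1$ and $B\ge1$, depending only on $L,\epsilon$, with the following property. For every $k$ and every 1-Lipschitz $G:\mathbb C\to\mathbb C$, there is a $B$-Lipschitz map $u$ with $|u-G|\le B\delta_k$ that is smooth on $\Omega_{k+K_1}$ and satisfies there*
$$|Du|+\delta_{k+K_1}|D^2u|\le\epsilon .$$

*Proof.* Apply Lemma 7 with $\Lambda$ large, taking $c\le1$. Consider the path metric with weight $1/c$ on $Z_{k+K_1}$ and $1/\Lambda$ elsewhere. By Lemma 7 it dominates Euclidean distance on $Y_k$. Extend the coordinates of $G|_{Y_k}$ by McShane's formula for this metric. The resulting map $u_0$ is $2/c$-Lipschitz, is locally $2/\Lambda$-Lipschitz on $\Omega_{k+K_1}$, and equals $G$ on $Y_k$.

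Write $\delta=\delta_{k+K_1}$. Take a Whitney partition of unity $\chi_i$ on $\Omega_{k+K_1}$, subordinate to discs $B(x_i,\delta(x_i)/100)$ of bounded overlap. Put $u=\sum\chi_iu_0(x_i)$ there, and $u=u_0$ elsewhere. Then $|u-u_0|\le C\delta/\Lambda$ and $|Du|+\delta|D^2u|\le C/\Lambda$ on $\Omega_{k+K_1}$. Conclude using (T1) and $\operatorname{dist}(\cdot,Y_k)\le\delta_k$. ∎

## 6. Proof of Theorem A

Write $u^*=(Du)^TDu$. If $u,u'$ are uniformly bi-Lipschitz and $|u^*-u'^*|\le C\epsilon$ a.e., then $u'\circ u^{-1}$ is $(1+O(\epsilon))$-bi-Lipschitz. We will construct a chain of such maps.

Fix a small $\epsilon$. Take $K_1,B$ from Lemma 8 and an integer $q\ge B/\epsilon$. Put $K=K_2+qK_1$, where $K_2$ will be large in terms of $L,\epsilon$.

For $t\in[0,1]$, $j\ge0$ and $m=jK$, define
$$G_j=f_m^{-1}\circ f_{m+tK}.$$
This map is $Y_{m+K}$-regular with a constant depending only on $L$. It fixes $Y_m$, so it preserves $\Omega_m$, and $\delta_m\circ G_j$ is comparable to $\delta_m$. On $\Omega_m$ put
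$$N_j=\big((1-t)f_0^*+tf_m^*\big)\circ G_j,\qquad \mathsf g_{j+1}=DG_j^T\,N_j\,DG_j,$$
and let $\mathsf g_0=f_0^*$. On $\Omega_m$, both $N_j$ and $\mathsf g_j$ are Hölder at scale $\delta_m$, with eigenvalues in $[1/C_0,C_0]$, where $C_0=C_0(L)$.

**The induction.** Starting with $F_0=f_0$, we construct homeomorphisms $F_j$ such that
$$F_j\text{ is }Y_m\text{-regular with constant }C_1,\qquad |F_j^*-\mathsf g_j|\le C_2\epsilon\ \text{ on }\Omega_m.\tag{6.1}$$
Here $C_1,C_2$ depend only on $L$. For small $\epsilon$, (6.1) places the eigenvalues of $F_j^*$ on $\Omega_m$ in $[1/(2C_0),2C_0]$. The constants $C$ and $O(\cdot)$ below use (6.1) only through this bound. The constant $C_1$ affects only the choice of $K_2$.

On $\Omega_m$, let $A=DF_j\circ G_j$, with polar decomposition $A=U(A^TA)^{1/2}$. Define
$$A_i=U\Big(\big(1-\tfrac iq\big)A^TA+\tfrac iqN_j\Big)^{1/2},\qquad0\le i\le q.$$
These matrices and their inverses are bounded, and $|A_i-A_{i-1}|\le C/q$. They are Hölder at scale $\delta_m$. Whitney smoothing on sufficiently small discs gives smooth matrix fields $Q_i$ on $\Omega_m$ with
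$$|Q_i-(A_i-A_{i-1})|\le\epsilon/q,\qquad \delta_m|DQ_i|+\delta_m^2|D^2Q_i|\le C',$$
where $C'$ depends on $L,\epsilon,C_1$, but not on $K_2$.

Put $k_0=m$ and $k_i=m+K_2+(i-1)K_1$ for $1\le i\le q+1$. Apply Lemma 8 at level $k_i$ to $G_j$, after dividing by its Lipschitz constant. This gives maps $u_i$ satisfying the estimates of that lemma up to a factor $C$. Define
$$F_{j+1}=F_j\circ G_j+\sum_{i=1}^qQ_i\,(G_j-u_i),$$
where the sum is zero on $Z_m$. By (T1) this map is Lipschitz. It equals $F_j$ on $Z_m$.

Since $|G_j-u_i|\le CB2^{-K_2}\delta_m$, the terms of $DF_{j+1}$ containing some $DQ_i$ total at most $\epsilon$ when $K_2$ is large. Now consider almost any point of $\Omega_{k_i}\setminus\Omega_{k_{i+1}}$.

- For $l>i$, the map $G_j-u_l$ vanishes on $Z_{k_l}$, so its derivative is zero.
- For $l<i$, we have $Du_l=O(\epsilon)$.
- The term $l=i$ contributes $O(B/q)=O(\epsilon)$.

Therefore
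$$DF_{j+1}=A_i\,DG_j+O(\epsilon)\quad\text{a.e. on }\Omega_{k_i}\setminus\Omega_{k_{i+1}},\qquad0\le i\le q.\tag{6.2}$$
The same formula holds with $i=q$ everywhere on $\Omega_{m+K}$.

Switch on the terms of the sum continuously, one at a time. The same computation shows that the derivative stays uniformly invertible. By (T2), $F_{j+1}$ is a bi-Lipschitz homeomorphism. Its derivative on $Z_m$ is inherited from earlier stages, so (6.2) bounds its distortion independently of $j$.

Since $A_q^TA_q=N_j$ exactly, we obtain $F_{j+1}^*=\mathsf g_{j+1}+O(\epsilon)$ on $\Omega_{m+K}$. The error from stage $j$ does not carry over, and this determines $C_2$. On $\Omega_{m+K}$ we also have
$$DF_{j+1}=\Big(A+\sum Q_i\Big)DG_j-\sum Q_iDu_i+\sum(DQ_i)(G_j-u_i).$$
At scale $\delta_{m+K}\le2^{-K}\delta_m$, the Hölder constants of $A$, of the $Q_i$, and of the last sum tend to zero as $K_2\to\infty$. Those of $DG_j$ and $Du_i$ depend only on $L$, and $\sum|Q_i|\le C$. This determines $C_1$, and then $K_2$, and completes the induction.

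**Dependence on $t$.** Stop after $\nu$ blocks and write $F^t=F_\nu$. This map equals $F_{j+1}$ on $Z_{(j+1)K}$. By (6.1) and (6.2), $(F^t)^*=\mathsf m^t+O(\epsilon)$ a.e., where
$$\mathsf m^t=DG_j^T\Big(\big(1-\tfrac iq\big)\,\mathsf g_j\circ G_j+\tfrac iqN_j\Big)DG_j .$$
The indices $j,i$ specify the layer containing the point; on $\Omega_{\nu K}$ take $j=\nu-1$ and $i=q$. They do not depend on $t$.

By (P2), $\operatorname{Lip}(f_{m+tK}-f_{m+t'K})\le\omega(|t-t'|)$, where $\omega$ depends only on $L,K$. These two maps agree on $Y_m$. Changing $t$ to $t'$ therefore moves $G_j$ by at most $C\omega(|t-t'|)\delta_m$.

The Hölder bounds now show that $N_j$ and $DG_j=(Df_m\circ G_j)^{-1}Df_{m+tK}$ are uniformly continuous in $t$ in $L^\infty(\Omega_m)$. The same follows for $\mathsf g_j$ and $\mathsf g_j\circ G_j$. Thus $t\mapsto\mathsf m^t\in L^\infty$ has a modulus of continuity depending only on $L,\epsilon$.

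At $t=0$, every $G_j$ is the identity and $\mathsf m^0=f_0^*$. At $t=1$, we have $\mathsf g_j=f_m^*$, so $\mathsf m^1=f_{m+K}^*=f_{\nu K}^*$ a.e. on each layer. Hence, for some $N=N(L,\epsilon)$, consecutive members of
$$f_0,\ F^0,\ F^{1/N},\ \dots,\ F^1,\ f_{\nu K}\tag{6.3}$$
differ by $(1+O(\epsilon))$-bi-Lipschitz maps. All members have distortion at most $C(L)$.

Translate the maps so that they send $0$ to $f(0)$. Let $\nu\to\infty$, and then $R_0\to\infty$, passing to subsequences by Arzelà–Ascoli. In the first limit $f_{\nu K}\to f$. In the second, $f_0$ tends to an affine map, because $Df_0$ is Hölder at a scale comparable to $R_0$. This affine map has distortion at most $C(L)$, so it factors into boundedly many affine maps with linear parts close to the identity. Taking $\epsilon$ small in terms of $\varepsilon$ proves Theorem A. ∎

## 7. Proof of Theorem B

(2)⇒(1). If $\operatorname{Lip}w<1$, then $\mathrm{id}+tw$ is the flow of the uniformly Lipschitz field $w\circ(\mathrm{id}+tw)^{-1}$, as in [BG]. Concatenate these flows.

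(1)⇒(3). For a Lipschitz flow, $|\partial_t\log(\phi_t(x)-\phi_t(y))|\le\operatorname{Lip}v_t$. Integrate in $t$.

(3)⇒(2). The map $f$ is bi-Lipschitz. It preserves orientation because the branch exists. Take the path of Proposition 6. Let $\Theta_s(x,y)$ be the continuous branch of $\arg\frac{f_s(x)-f_s(y)}{x-y}$ that agrees with the given branch for $f$ at one pair of points of $Y_0$.

For distinct $a,b\in Y_k$, the number $\Theta_s(a,b)$ is constant for $s\ge k$ and tends to the value for $f$. By (P2), it is therefore uniformly bounded for $s\ge\max(k-1,0)$.

Let $x\in\Omega_k$ and $\max(k-1,0)\le s\le k$. Move the pair given by admissibility at $x$ to $(x,x+c\delta_k(x))$, along a path of length $O(\delta_k(x))$ that keeps the two points $c\delta_k(x)$ apart. Then shrink the pair to $x$. By regularity, $\Theta_s$ changes by a bounded amount.

It follows that $Df_s(x)$, for $s\le k$ and $x\in\Omega_k$, lifts continuously to a fixed compact subset of the universal covering group of $GL_2^+(\mathbb R)$. Give this group the coordinates (lifted polar angle, $A^TA$). Write $[A,A']_t$ for linear interpolation in these coordinates.

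We repeat §6 with matrices in place of metrics. Put
$$M_0=Df_0,\qquad P_j=[Df_0,Df_m]_t\circ G_j,\qquad M_{j+1}=P_j\,(Df_m\circ G_j)^{-1}Df_{m+tK}.$$
These fields take values in a fixed compact subset of the covering group. Replace the second condition in (6.1) by $|DF_j-M_j|\le C_2\epsilon$. Lift $A=DF_j\circ G_j$ close to $M_j\circ G_j$, and take $A_i=[A,P_j]_{i/q}$.

The $A_i$ satisfy the same bounds as before, and $A_q=P_j$ exactly. The induction is therefore unchanged, and it gives
$$DF^t=[M_j\circ G_j,P_j]_{i/q}\,DG_j+O(\epsilon)\quad\text{a.e.}$$
As in §6, the main term is uniformly continuous in $t$. It equals $Df_0$ at $t=0$ and $Df_{\nu K}$ at $t=1$. Consecutive members $u,u'$ of (6.3) now satisfy $\operatorname{Lip}(u'\circ u^{-1}-\mathrm{id})\le C\epsilon$. Pass to the limit as before. ∎

## 8. Proof of Theorem C

Write $\mathbb R^n=\mathbb R^k\times\mathbb R^3$, with $k=n-3$, coordinates $(x,y)$, and projection $\operatorname{pr}(x,y)=y$. An *$N$-factorization* of $f$ is a tuple $F=(f_1,\dots,f_N)$ such that $f_N=f$ and every $h_j=f_j\circ f_{j-1}^{-1}$ is a $\frac32$-bi-Lipschitz homeomorphism, where $f_0=\mathrm{id}$. After normalizing by translations, $N$-factorizations are compact under locally uniform convergence.

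We construct a periodic map with no factorization that is affine along certain parallel planes. We then show that a uniform bound on the number of factors would produce such a factorization.

### 8.1 A periodic diffeomorphism

Let $X$ be $\mathbb R^3$ minus the vertical axis. Its universal cover is $\tilde X=\{(r,\vartheta,z):r>0\}$, with deck translation $\vartheta\mapsto\vartheta+1$. Let $p\in X$ have lifts $p^m=(2,m,0)$. Let $\mathcal C=\{r\le1\}\subset\mathbb R^3$ and $P=\mathcal C\cup\{p\}$.

Put $o=(1,0,0)\in\tilde X$. Let $\mathcal P$ be the space of paths from $p^0$ to $o$ in $\tilde X\setminus\{p^1\}\simeq S^2$. This space is path-connected. A loop in it sweeps out a sphere, whose degree about $p^1$ identifies $\pi_1\mathcal P$ with $\mathbb Z$. Let $\gamma\in\mathcal P$ be the straight segment.

Let $V\subset\tilde X$ be the $\frac14$-neighbourhood of $[p^0,p^1]$ in these coordinates. Choose a smooth map $\xi:[0,1]^2\to V\setminus\{p^1\}$ that equals $p^0$ near the boundary and has degree 1 about $p^1$. Let $\beta$ be a bump function of very small support, equal to 1 near $0$. Let $\Psi_{s,u}$ be the flow in $u$, starting at the identity, of
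$$\beta(y-\xi(s,u))\,\partial_u\xi(s,u).$$
It is supported in a compact subset of $V\setminus\{p^1\}$. Near $p^0$ it is translation by $\xi(s,u)-p^0$. Put $\Psi_{s,u}=\mathrm{id}$ for $s\notin[0,1]$.

On $\mathbb R\times\tilde X$ use the coordinates $(s,y)$, where $s=x_1-2\vartheta$. Consider the diffeomorphism $(s,y)\mapsto(s,\Psi_{s,u}y)$. Its conjugates under $(x_1,\vartheta)\mapsto(x_1+10a,\vartheta+m)$, for $a,m\in\mathbb Z$, are supported in the pairwise disjoint sets
$$([0,1]+10a-2m)\times\big(V+(0,m,0)\big).$$
Their product descends to a diffeomorphism $\Phi_u$ of $\mathbb R\times\mathbb R^3$, of period 10 in $x_1$.

Let $g$ act as $\Phi_1$ on $(x_1,y)$ and fix $x_2,\dots,x_k$. It is the identity near $\mathbb R^k\times P$.

The loop $s\mapsto\operatorname{pr}\tilde g(se_1,\gamma)$, $0\le s\le10$, has degree $\pm1$. Indeed, it is stationary outside $[0,1]\cup[2,3]$. The part over $[2,3]$ stays in the convex set $\{\vartheta<\frac12\}$ and has degree zero. For the part over $[0,1]$, consider the cube $(s,u,r)\mapsto\Psi_{s,u}(\gamma(r))$. It avoids $p^1$, and its only nondegenerate faces are this loop and $\xi$.

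Call a factorization of $g$ *straight* if there are linear maps $A_j$ with
$$f_j(x,y)=A_jx+f_j(0,y)\qquad(x\in\mathbb R^k,\ y\in P).$$

**Lemma 9.** *The map $g$ has no straight factorization.*

*Proof.* Suppose it has one. Rotate the intermediate maps so that each $A_j$ has image $\mathbb R^k\times\{0\}$. Then $f_j$ sends $\mathbb R^k\times\{p\}$, $\mathbb R^k\times\mathcal C$ and $\mathbb R^k\times X$ onto products $\mathbb R^k\times\{p_j\}$, $\mathbb R^k\times\mathcal C_j$ and $\mathbb R^k\times X_j$.

Lift these homeomorphisms to universal covers. This defines points $p_j^0,p_j^1,o_j$ in the contractible 3-manifold $\tilde X_j$, with $\tilde X_j\setminus\{p_j^1\}\simeq S^2$, and corresponding path spaces $\mathcal P_j$. Define
$$a_j(s)=\operatorname{pr}\tilde f_j(se_1,\gamma)\in\mathcal P_j,\qquad b_j(s)\sigma=\operatorname{pr}\tilde h_{j+1}(sA_je_1,\sigma)\in\mathcal P_{j+1}\quad(\sigma\in\mathcal P_j).$$

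Choose an increasing sequence $s_\nu\in10\mathbb Z$ along which all the maps $f_j(\,\cdot+s_\nu e_1)-s_\nu A_je_1$ converge locally uniformly. Then $a_j(s_\nu)$ converges, and $b_j(s_\nu)$ converges uniformly on compact families of paths.

If a family of paths converges along $s_\nu$, then for large $\nu$ its restriction to $[s_\nu,s_{\nu+1}]$ closes up to a loop by a short straight-line homotopy. Call the family *trivial* if these loops are null-homotopic for all large $\nu$. Homotopies that converge uniformly along $s_\nu$ preserve triviality.

The family $a_0$ is constant. The loops of $a_N$ have degree $\pm(s_{\nu+1}-s_\nu)/10\ne0$. We reach a contradiction by showing that triviality passes from $a_j$ to $a_{j+1}$.

*Step 1: the family $b_j(s)\sigma$ is trivial for each fixed $\sigma$.* Since $\mathcal P_j$ is path-connected, one choice of $\sigma$ suffices. Let $q\in\partial\mathcal C_j\subset X_j$ be a point of $\mathcal C_j$ nearest to $p_j$, at distance $R$. Let $\sigma$ follow the lift of $[p_j,q]$, and then continue to $o_j$ within the path-connected preimage of $\mathcal C_j$. The image of the second part under $b_j(s)$ does not depend on $s$.

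Let $u(s,r)\in X_{j+1}$, $0\le r\le R$, be the image of the first part, where $r$ is distance from $p_j$. Its endpoints $p'=p_{j+1}$ and $q'$ do not depend on $s$. The map $h_{j+1}$ sends the horizontal $k$-planes over $p_j$ and $\mathcal C_j$ onto horizontal $k$-planes. Comparing distances to these planes gives
$$\tfrac23r\le|u-p'|\le\tfrac32r,\qquad |u-q'|\le\tfrac32(R-r),\qquad\operatorname{dist}(p',\mathcal C_{j+1})\ge\tfrac23R.$$

Let $\ell$ be the ray from $p'$ pointing away from $q'$, stopped if it leaves $X_{j+1}$. If $u(s,r)\in\ell$, then $\frac32(R-r)\ge\frac23(R+r)$, so $r\le5R/13$. In that case
$$u(s,[0,r])\subset\overline B(p',15R/26)\subset B(p',2R/3)\subset X_{j+1}.$$
The lifted point therefore lies on the lift of $\ell$ starting at $p^0_{j+1}$.

Consequently all the lifted paths miss the proper ray $\tilde\ell$ obtained by lifting $\ell$ from $p^1_{j+1}$. The same holds for their limit along $s_\nu$, and hence for the closed-up spheres when $\nu$ is large.

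Such a sphere bounds a compact 3-chain in $\tilde X_{j+1}$. The multiplicity of the chain is constant along $\tilde\ell$ and is zero far out. So the sphere has degree zero about $p^1_{j+1}$. This proves Step 1.

*Step 2.* Moving the $\mathbb R^k$-component of $\tilde f_j(se_1,\gamma)$ linearly to $sA_je_1$ homotopes $a_{j+1}(s)$ to $b_j(s)a_j(s)$. Suppose $a_j$ is trivial, and put $\sigma=\lim a_j(s_\nu)$.

On $[s_\nu,s_{\nu+1}]$, the family $a_j$ is homotopic, with fixed endpoints, to a family uniformly close to $\sigma$. Apply $b_j(s)$ to this homotopy, and then slide the nearby family to $\sigma$. The last move changes the endpoints only slightly. Thus $b_j(s)a_j(s)$ and $b_j(s)\sigma$ give homotopic loops. By Step 1, $a_{j+1}$ is trivial. ∎

### 8.2 A uniform bound forces a straight factorization

We can truncate $g$ by keeping finitely many periods and replacing $u=1$ by a cutoff function of $x_2,\dots,x_k$ with gradient at most 1. For each $M$, this gives a diffeomorphism equal to $g$ on $[-M,M]^k\times\mathbb R^3$ and supported within bounded distance of $[-M,M]^k\times\{0\}$. These truncations have a common bi-Lipschitz constant $L$.

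Let $\mathcal F$ be the class of $L$-bi-Lipschitz diffeomorphisms of $\mathbb R^n$ that are smoothly isotopic to the identity with compact support. It contains the truncations.

**Lemma 10.** *For every $N$, some member of $\mathcal F$ has no $N$-factorization.*

*Proof.* Suppose all members have one. For a factorization $F$, put
$$\mathcal E_F(y)=\int_{[0,1]^k}|D_xF(x,y)|^2\,dx,$$
using the Hilbert–Schmidt norm.

A *test* is a pair $(f,S)$, where $f\in\mathcal F$, the set $S\subset\mathbb R^3$ is finite and nonempty, and $f$ is the identity near $[0,1]^k\times S$. Its *value* is
$$\inf_F\ \max_{y\in S}\mathcal E_F(y),$$
where the infimum is over $N$-factorizations of $f$. Let $\Lambda<\infty$ be the supremum of all values.

Fix $\eta>0$, an integer $M\ge1$, and a finite nonempty $P'\subset P$. Choose a test $(f,S)$ of value greater than $\Lambda-\eta$. For small $\rho$, insert near each cube $[0,1]^k\times\{y\}$, $y\in S$, a truncation of $g$ scaled by $\rho$ and translated by $(0,y)$. Truncate just outside the cube, so that the inserted map agrees with the scaled $g$ over a neighbourhood of $[0,1]^k$.

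The supports are disjoint from one another and from that of $f$. The resulting map $f^\rho$ thus lies in $\mathcal F$, and $(f^\rho,S+\rho P')$ is a test. So it has a factorization $F^\rho$ with $\mathcal E_{F^\rho}\le\Lambda+\eta$ on $S+\rho P'$.

Let $\rho\to0$ with $1/(20M\rho)$ an integer. Along a subsequence, $F^\rho$ tends to a factorization $F$ of $f$. For some $y\in S$ we have $\mathcal E_F(y)>\Lambda-\eta$. For each $y'\in P'$, the derivative $D_xF^\rho(\cdot,y+\rho y')$ converges weakly in $L^2$ to $D_xF(\cdot,y)$. Expanding the square gives
$$\limsup_{\rho\to0}\int_{[0,1]^k}\big|D_xF^\rho(x,y+\rho y')-D_xF(x,y)\big|^2dx\le2\eta.$$

Partition $[0,1]^k$ into cubes of side $20M\rho$. The averages of $D_xF(\cdot,y)$ over these cubes converge to it in $L^2$. So for small $\rho$ there are a cube $Q$ and a matrix $A$, bounded in terms of $N$ and $n$, with
$$\sum_{y'\in P'}\frac1{|Q|}\int_Q\big|D_xF^\rho(x,y+\rho y')-A\big|^2dx\le3\eta|P'|.$$

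Rescale by $1/\rho$ about the centre of $Q\times\{y\}$. The centre of $Q$ lies in $10\rho\mathbb Z^k$, so the rescaled $f^\rho$ equals $g$ on $[-10M,10M]^k\times B(0,M)$.

Now let $M\to\infty$, let $P'$ increase to a dense subset of $P$, and choose $\eta$ with $\eta|P'|M^k\to0$. A subsequential limit of the rescaled factorizations is a straight factorization of $g$. This contradicts Lemma 9. ∎

Lemma 10 is the second assertion of Theorem C. For the first, choose $g_N\in\mathcal F$ with no $N$-factorization. Place scaled copies of these maps in the disjoint balls $B(2^{-i}e_1,8^{-i})$, $i\ge1$, using each $g_N$ infinitely often, and extend by the identity. The result is $L$-bi-Lipschitz and smooth away from the origin.

If it had an $N$-factorization, rescaling about the copies of $g_N$ and passing to a limit would give an $N$-factorization of $g_N$. This contradiction proves Theorem C. ∎
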